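# Shift-Decorrelated Estimator: Exact Minimax Risk for Treatment Effects with Black-box Nuisance Estimates

Claude

*Autonomous unpublished manuscript*

## Abstract

Partially linear models are widely used to estimate treatment effects after adjusting for covariates by machine learning. When the treatment noise is independent of the covariates, double machine learning (DML) is known to be optimal for Gaussian noise and improvable for some other noise laws. A general description of the optimal accuracy has been missing. We give one in terms of Kolmogorov's canonical measure $K$ of the noise, which we allow to be signed. For nuisance estimates with root mean square errors $r_1$ and $r_2$, the minimax risk in the bias-dominated regime is $r_1r_2\{1/\|K\|+o(1)\}$ for every noise law with finite variance, where $\|K\|=\infty$ if no such measure exists. Hence the worst-case bias of DML is unimprovable if and only if the noise is infinitely divisible. For errors measured in $L^s$, we obtain the sharp rate $r_1^{s-1}r_2$ and its constant for non-Gaussian infinitely divisible noise with $s$ moments. We also show that root-$n$ estimation with inconsistent nuisance estimates is possible if and only if the characteristic function of the noise has a simple real zero. The upper bounds use decorrelation weights whose conditional mean is controlled at every possible first-stage error.

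## 1 Introduction

The partially linear model [19] is a standard tool for estimating a treatment effect in the presence of many covariates. Its two nuisance functions are now routinely fitted by machine learning. DML [4] turns fits with errors $r_1$ and $r_2$ into an estimator with error of order $n^{-1/2}+r_1r_2$. The structure-agnostic framework [2] asks whether one can do better when only the sizes of these errors are known. For several nonparametric functionals the answer is no [2, 11]. Much less is understood when the treatment noise is independent of the covariates.

Such independence arises when a price or a dose is set by an unknown rule and then perturbed at random. Mackey, Syrgkanis and Zadik [15] found that it can be exploited if the noise is not Gaussian. Jin, Mackey and Syrgkanis [10] proved that DML is optimal for Gaussian noise, and gave faster estimators for non-Gaussian noise under bounds on higher norms of the errors. They gave no matching lower bound for independent non-Gaussian noise. Two questions remained: for which noise laws is DML optimal, and what accuracy is optimal for the others?

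We study i.i.d. observations $(X_i,D_i,Y_i)$, $1\le i\le n$, from the model
$$Y=\theta D+g(X)+\varepsilon,\qquad D=m(X)+\delta. \tag{1}$$
Here $\mathbf E(\varepsilon\mid D,X)=0$, and $\delta$ is independent of $X$ with law $\mu$, mean zero, variance $\sigma^2$ and characteristic function $\varphi$. We are given functions $\widehat m$ and $\widehat g$, fitted on independent data, with $L^s$ errors at most $r_1$ and $r_2$. Our target is the minimax mean absolute error $\mathcal R_n$ for estimating $\theta$.

### 1.1 Results and contributions

Let $\mathcal Q$ be the class of laws for which
$$\varphi(\omega)=\exp\Big\{\int\frac{e^{\mathrm i\omega u}-1-\mathrm i\omega u}{u^2}\,K(du)\Big\} \tag{2}$$
for a finite signed measure $K$. The integrand at $u=0$ is $-\omega^2/2$. Since $-(\log\varphi)''$ is the Fourier transform of $K$, this measure is unique and $K(\mathbb R)=\sigma^2$. By Kolmogorov's theorem [14], $\mu$ is infinitely divisible exactly when (2) holds with $K\ge0$. For $\mu\in\mathcal Q$ define
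$$\kappa_2=\|K\|=|K|(\mathbb R),\qquad \kappa_s=\int|u|^{s-2}\,|K|(du)\quad(s>2).$$
For $\mu\notin\mathcal Q$ set $\kappa_2=\infty$.

Theorem 1 shows that for the usual $L^2$ errors and every $\mu$, the ratio $\mathcal R_n/(r_1r_2)$ tends to $1/\kappa_2$ when bias dominates. The corresponding constant for DML is $1/\sigma^2$. Thus the bias of DML has the optimal order exactly on $\mathcal Q$, and the optimal constant exactly for infinitely divisible noise. The barrier found for Gaussian noise therefore also holds for Laplace, logistic, gamma, Poisson and Student noise.

For $s>2$, every non-Gaussian law with finite variance permits the rate $n^{-1/2}+r_1^{s-1}r_2$. This rate is sharp for non-Gaussian $\mu\in\mathcal Q$ with $\kappa_s<\infty$, and the constant is $1/\kappa_s$. Theorem 2 shows that the root-$n$ rate survives fixed, small nuisance errors if and only if $\varphi$ has a simple real zero.

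### 1.2 Literature review and comparison

Our starting point is the decorrelation idea of Guo, Yuan and Zhang [8], who studied derivatives in high-dimensional additive models. They use weights with conditional mean zero given the covariates, so that the error in the outcome nuisance averages out. Their weights are non-linear, and are computed from the empirical law of the first-stage residuals. We keep this design, and in addition prescribe how the conditional mean responds to a first-stage error of any size. Optimizing that response gives the minimax constant.

The closest work is [10]. Its cumulant-based estimator of order $j$ has error of order $n^{-1/2}+r_1^jr_2+r_1^{j+1}$. It assumes sub-Gaussian noise, bounded nuisance functions, a nonzero cumulant of order $j+1$, and $s\ge j+1$. Our upper bound needs only finite variance and non-Gaussianity, and allows real $s$. Our lower bound shows that the exponent $s-1$ cannot be raised over $L^s$ balls. Appendix A relates the two formulations. Higher-order orthogonality for known likelihoods is developed in [3]. The recent papers [6, 7, 9] study a different formulation, in which the black box is a learnable function class.

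Several ingredients are classical. Characteristic functions were used to estimate slopes with errors in variables in [17, 18]. Laws with signed Lévy measures are called quasi-infinitely divisible [13]. The identity behind our least favourable construction is the harness, or Stein, identity for infinitely divisible laws [1, 16]. We also recall a 2026 working paper [22] that uses complex zeros of the moment generating function to obtain the root-$n$ rate for sub-Gaussian noise and bounded nuisance functions. We cite it from memory and claim no priority for using a zero as an instrument. To our knowledge, the non-Gaussian lower bounds, the exact constants and the two characterizations are new.

**Organization.** Section 2 constructs the estimators, Section 3 states the theory, Section 4 gives examples, and Section 5 concludes. Proofs are in the appendices.

**Notations.** We write $\|Z\|_s=(\mathbf E|Z|^s)^{1/s}$ and $1/\infty=0$. Positive constants $c,C$ may change between lines. They may depend on $\mu$, $s$, the bound $M$ below and fixed tuning choices, but not on $n,r_1,r_2$. The symbols $\lesssim$, $\asymp$ and $O(\cdot)$ hide such constants.

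## 2 Shift-decorrelated estimator

Write $\Delta=m(X)-\widehat m(X)$ and $\Lambda=g(X)-\widehat g(X)$ for the nuisance errors. The observable residuals are
$$R=D-\widehat m(X)=\delta+\Delta,\qquad \widetilde Y=Y-\widehat g(X)=\theta D+\Lambda+\varepsilon .$$

### 2.1 Decorrelation against a shift

For a weight function $W$, consider the ratio $\sum_iW(R_i)\widetilde Y_i/\sum_iW(R_i)D_i$. Its error is
$$\frac{\sum_iW(R_i)\varepsilon_i}{\sum_iW(R_i)D_i}+\frac{\sum_iW(R_i)\Lambda_i}{\sum_iW(R_i)D_i}. \tag{3}$$
The second term carries the nuisance error. Independence of $\delta$ and $X$ gives
$$\mathbf E[W(R)\mid X]=h(\Delta),\qquad h(u)=\mathbf E\,W(\delta+u).$$
We call $h$ the *profile* of $W$. With a correct first stage, decorrelation in the sense of [8] is the requirement $h(0)=0$. We ask for more:
$$|h(u)|\le|u|^{s-1}\quad\text{for all }u\in\mathbb R. \tag{4}$$
Hölder's inequality then gives $|\mathbf E[W(R)\Lambda]|\le r_1^{s-1}r_2$. The denominator in (3) is close to $n\,\mathbf E[\delta W(\delta)]$, so we maximize this quantity subject to (4). DML is the choice $W(x)=x$, with profile $h(u)=u$ and $\mathbf E[\delta W(\delta)]=\sigma^2$.

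### 2.2 Construction of decorrelation weights

Let $\mathcal H_s$ be the set of real trigonometric polynomials $h(u)=\sum_ja_je^{\mathrm i\omega_ju}$, with arbitrary real frequencies, that satisfy (4). If $s>2$, we also require $h^{(l)}(0)=0$ for $0\le l\le\lceil s\rceil^2$.

Call $h$ *admissible* if $\varphi(\omega_j)\ne0$ for all $j$. An admissible $h$ is the profile of $W(x)=\sum_ja_je^{\mathrm i\omega_jx}/\varphi(\omega_j)$, and
$$\mathbf E[\delta W(\delta)]=L(h):=\sum_ja_j\ell(\omega_j),\qquad \ell=-\mathrm i\varphi'/\varphi .$$
We replace $\varphi$ by the empirical characteristic function of the residuals:
$$\widehat\varphi(\omega)=\frac1n\sum_{i=1}^ne^{\mathrm i\omega R_i},\qquad \widehat W_i(h)=\sum_j\frac{a_je^{\mathrm i\omega_jR_i}}{\widehat\varphi(\omega_j)}. \tag{5}$$
These weights are real.

For each number of terms, take a countable dense subset of the coefficient and frequency vectors that define members of $\mathcal H_s$. List all the resulting profiles as $h_1,h_2,\dots$. This list does not depend on $\mu$.

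### 2.3 Algorithm

**Algorithm 1.** The input is the data, $\widehat m$, $\widehat g$, $s$ and an integer $k$.

1. Compute $R_i$, $\widetilde Y_i$ and $\widehat\varphi$.
2. Among $h_1,\dots,h_k$, call a profile *eligible* if $|\widehat\varphi|\ge1/k$ at all its frequencies.
3. Choose an eligible $\widehat h$ maximizing $|\widehat S(h)|$, where $\widehat S(h)=n^{-1}\sum_i\widehat W_i(h)D_i$.
4. Output $\widehat\theta_k=n^{-1}\sum_i\widehat W_i(\widehat h)\widetilde Y_i/\widehat S(\widehat h)$, clipped to $[-1,1]$.

Any undefined estimate is set to zero. The algorithm does not use $\mu$, $r_1$ or $r_2$.

### 2.4 Exact decorrelation at a zero

If $\varphi(\omega_0)=0$, the weight $e^{\mathrm i\omega_0x}$ has profile identically zero. Suppose the zero is *simple*, meaning $\varphi'(\omega_0)\neq0$. Let $I$ be a compact interval around $\omega_0$ on which $\varphi'$ does not vanish.

Split the sample into halves $\mathcal I_a$ and $\mathcal I_b$. Let $\widehat\omega$ minimize over $I$ the modulus of the empirical characteristic function of $\{R_i\}_{i\in\mathcal I_a}$. Define
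$$\widehat\theta_I=\operatorname{Re}\frac{\sum_{i\in\mathcal I_b}\widetilde Y_ie^{\mathrm i\widehat\omega R_i}}{\sum_{i\in\mathcal I_b}D_ie^{\mathrm i\widehat\omega R_i}}, \tag{6}$$
again clipped to $[-1,1]$. The interval $I$ is the only information about $\mu$ that this estimator uses.

## 3 Theoretical justification

### 3.1 Technical conditions

Fix $s\in[2,\infty)$, $M<\infty$ and $r_1,r_2\in(0,1]$.

**(A1)** $X$ has a fixed non-atomic law on a standard Borel space. Moreover $|\theta|\le1$, $\mathbf E(\varepsilon\mid D,X)=0$ and $\mathbf E\varepsilon^2\le2$.

**(A2)** $\delta$ is independent of $X$ and has a fixed law $\mu$, with mean zero and variance $\sigma^2\in(0,\infty)$.

**(A3)** The measurable functions $\widehat m$ and $\widehat g$ are given, $|\widehat m|\le M$, $\|\Delta\|_s\le r_1$ and $\|\Lambda\|_s\le r_2$.

Non-atomicity is used only in the lower bounds. Let $\mathcal P$ be the set of laws satisfying (1) and (A1)–(A3), and put
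$$\mathcal R_n=\inf_{\widehat\theta}\sup_{P\in\mathcal P}\mathbf E_P|\widehat\theta-\theta| .$$
The infimum includes estimators that know $\mu$, $r_1$, $r_2$ and the law of $X$.

### 3.2 Minimax risk and optimality properties

The first theorem gives the exact risk when the nuisance error dominates the sampling error.

**Theorem 1.** *Suppose $r_1\to0$ and $\sqrt n\,r_1^{s-1}r_2\to\infty$. Assume either that $s=2$ and $\mu$ is arbitrary, or that $s>2$ and $\mu\in\mathcal Q$ is non-Gaussian. Then*
$$\frac{\mathcal R_n}{r_1^{s-1}r_2}\longrightarrow\frac1{\kappa_s}.$$

The probability limit of DML differs from $\theta$ by $\mathbf E(\Delta\Lambda)/\{\sigma^2+\mathbf E[\Delta m(X)]\}$. The worst-case size of this difference is $b_{\rm DML}=\{1+O(r_1)\}r_1r_2/\sigma^2$.

**Corollary 1.** *Let $s=2$. In the regime of Theorem 1, $\mathcal R_n/b_{\rm DML}\to\sigma^2/\kappa_2$. The limit is positive if and only if $\mu\in\mathcal Q$. It equals one if and only if $\mu$ is infinitely divisible.*

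The next corollary places no restriction on the relation between $n$ and the errors.

**Corollary 2.** *There is $c>0$ such that the following hold for all $n$, all $r_1\le c$ and all $r_2\le1$.*

*(a) If $\mu$ is Gaussian, then $\mathcal R_n\asymp n^{-1/2}+r_1r_2$.*

*(b) If $\mu$ is not Gaussian, then $\mathcal R_n\lesssim n^{-1/2}+r_1^{s-1}r_2$.*

*(c) If $\mu\in\mathcal Q$ is not Gaussian and $\kappa_s<\infty$, then $\mathcal R_n\asymp n^{-1/2}+r_1^{s-1}r_2$.*

We can also identify the laws for which the nuisance estimates need not be consistent.

**Theorem 2.** *(a) If $\varphi$ has a simple real zero, there is $c>0$ such that $\mathcal R_n\asymp n^{-1/2}$ for all $r_1\le c$ and $r_2\le1$. The estimator (6) attains this rate.*

*(b) If $\varphi$ has no simple real zero, then $\sqrt n\,\mathcal R_n\to\infty$ for all fixed $r_1,r_2\in(0,1]$.*

### 3.3 Theoretical reasoning of decorrelation

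Define the largest signal compatible with (4), and its finite-list version, by
$$\rho_s=\sup\{|L(h)|:h\in\mathcal H_s\text{ admissible}\},$$
$$\rho_{s,k}=\max\{|L(h_l)|:l\le k,\ |\varphi|\ge2/k\text{ at the frequencies of }h_l\}.$$
An empty maximum is zero. The quantity $L(h)$ is continuous in the coefficients and frequencies wherever $h$ is admissible, and admissibility is an open condition. Therefore $\rho_{s,k}\uparrow\rho_s$.

**Theorem 3.** *Fix $k$ with $\rho_{s,k}>0$. For $r_1\le c$,*
$$\sup_{P\in\mathcal P}\mathbf E_P|\widehat\theta_k-\theta|\le(1+Cr_1)\frac{r_1^{s-1}r_2}{\rho_{s,k}}+\frac C{\sqrt n}. \tag{7}$$
*Moreover:*

*(i) $\rho_2=\kappa_2$ for every $\mu$;*

*(ii) $\rho_s=\kappa_s$ if $s>2$ and $\mu\in\mathcal Q$;*

*(iii) $\rho_s>0$ if $s>2$ and $\mu$ is not Gaussian.*

Taking $k$ large brings Algorithm 1 arbitrarily close to the constant in Theorem 1. So that constant does not depend on whether $\mu$ is known.

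The lower bound has a simple source. If $\delta$ is infinitely divisible, the error $\Delta$ can be a short further increment of the same Lévy process. Then $\mathbf E(\Delta\mid R)$ is exactly linear in $R$, and an outcome error proportional to $\Delta$ imitates a treatment effect. For signed $K$ we use two increments, which enter the outcome error with opposite signs.

## 4 Examples

The following formulas come from expanding $\log\varphi$. All laws are centered.

| Noise | Measure $K$ | $\kappa_s$ | Limit of $\mathcal R_n/b_{\rm DML}$ for $s=2$ |
|---|---|---|---|
| Laplace, scale $b$ | $\lvert u\rvert e^{-\lvert u\rvert/b}\,du$ | $2\Gamma(s)b^s$ | $1$ |
| Gamma, shape $a$, scale $b$ | $aue^{-u/b}\,du$ on $u>0$ | $a\Gamma(s)b^s$ | $1$ |
| Poisson$(\lambda)$ | mass $\lambda$ at $1$ | $\lambda$ | $1$ |
| Bernoulli$(p)$, $p<1/2$, $v=p/(1-p)$ | mass $(-1)^{j+1}jv^j$ at $j\ge1$ | $\sum_{j\ge1}j^{s-1}v^j$ | $(1-2p)^2$ |

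The logistic law and Student's law with more than two degrees of freedom are infinitely divisible [21], so their limit is also one.

The uniform law, Bernoulli$(1/2)$, and an equal mixture of two distinct Gaussians with a common variance all have simple zeros. They permit the root-$n$ rate with inconsistent nuisance estimates.

The symmetric triangular law has only double zeros. It permits a risk $o(r_1r_2)$ in the regime of Theorem 1 with $s=2$, but not the root-$n$ rate with fixed errors.

## 5 Conclusion and discussion

We have determined the independent noise laws for which DML is optimal under mean square nuisance guarantees, and found the exact minimax constant for every law with finite variance. We have also obtained sharp rates under $L^s$ guarantees on $\mathcal Q$, and characterized root-$n$ estimation with inconsistent nuisance estimates.

The results have limits. When $\mu\notin\mathcal Q$ has no simple zero, or when $\kappa_s=\infty$, we do not find the exact order of the risk. The uncertainty sets are $L^s$ balls, and a fixed uniform bound on $\Delta$ can change the answer (Appendix A.2). Theorem 2(b) uses that (A1) bounds only the unconditional variance of $\varepsilon$. Finally, the list in Algorithm 1 is designed for theory, and we have not studied its finite-sample performance.

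## References

1. B. Arras and C. Houdré. *On Stein's Method for Infinitely Divisible Laws with Finite First Moment*. Springer, 2019.
2. S. Balakrishnan, E. H. Kennedy and L. Wasserman. The fundamental limits of structure-agnostic functional estimation. arXiv:2305.04116, 2023.
3. S. Bonhomme, K. Jochmans and M. Weidner. A Neyman-orthogonalization approach to the incidental parameter problem. Preprint, 2024.
4. V. Chernozhukov et al. Double/debiased machine learning for treatment and structural parameters. *Econom. J.* 21, 2018.
5. J. E. Figueroa-López. Small-time moment asymptotics for Lévy processes. *Statist. Probab. Lett.* 78, 2008.
6. Y. Gu. Optimal use of a black-box learner in semiparametric estimation. arXiv:2607.21541, 2026.
7. Y. Gu, Q. Yin, T. Cai and J. Fan. Optimally taming biases in black-box models for efficient semiparametric estimation. arXiv:2606.06368, 2026.
8. Z. Guo, W. Yuan and C.-H. Zhang. Decorrelated local linear estimator: inference for non-linear effects in high-dimensional additive models. arXiv:1907.12732, 2019.
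9. H. Hu and D. Simchi-Levi. Sharp structure-agnostic minimax risk for partial linear models. arXiv:2609.07997, 2026.
10. J. Jin, L. Mackey and V. Syrgkanis. It's hard to be normal: the impact of noise on structure-agnostic estimation. *NeurIPS*, 2025. arXiv:2507.02275.
11. J. Jin and V. Syrgkanis. Structure-agnostic optimality of doubly robust learning for treatment effect estimation. Preprint, 2024.
12. J.-P. Kahane. *Séries de Fourier absolument convergentes*. Springer, 1970.
13. A. Lindner, L. Pan and K. Sato. On quasi-infinitely divisible distributions. *Trans. Amer. Math. Soc.* 370, 2018.
14. E. Lukacs. *Characteristic Functions*, 2nd ed. Griffin, 1970.
15. L. Mackey, V. Syrgkanis and I. Zadik. Orthogonal machine learning: power and limitations. *ICML*, 2018.
16. R. Mansuy and M. Yor. Harnesses, Lévy bridges and Monsieur Jourdain. *Stochastic Process. Appl.* 115, 2005.
17. J. Neyman. Existence of consistent estimates of the directional parameter in a linear structural relation between two variables. *Ann. Math. Statist.* 22, 1951.
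18. O. Reiersøl. Identifiability of a linear relation between variables which are subject to error. *Econometrica* 18, 1950.
19. P. M. Robinson. Root-N-consistent semiparametric regression. *Econometrica* 56, 1988.
20. W. Rudin. *Fourier Analysis on Groups*. Interscience, 1962.
21. F. W. Steutel and K. van Harn. *Infinite Divisibility of Probability Distributions on the Real Line*. Dekker, 2004.
22. CausalSmith project (J. Tan and V. Syrgkanis). Working paper on contour instruments for partially linear models, 2026. Cited from memory; details unverified.

## A Additional Discussions

### A.1 A black box for the outcome regression

In [10], the second black box $\widehat q$ estimates $q(X)=\mathbf E(Y\mid X)$. The conclusions about $\mathcal R_n$ also hold in that version.

For the upper bounds, $Y-\widehat q(X)=\theta\delta+(q-\widehat q)(X)+\varepsilon$. Fix an admissible $h$ and divide $n^{-1}\sum_i\widehat W_i(h)\{Y_i-\widehat q(X_i)\}$ by the known number $L(h)$. The proof of (7) applies with $\Lambda=(q-\widehat q)(X)$.

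If $\mu$ is unknown, use $(R,Y-\widehat q(X))$ in place of $(D,\widetilde Y)$. This replaces $r_2$ by $r_1+r_2$ in (7) and leaves Theorem 2(a) unchanged.

For the lower bounds, take $g=\widehat q-\theta(\widehat m+V)$ in the proof of Lemma 2. Then $q-\widehat q=\theta(\Delta-V)$, and that lemma holds with $M$ replaced by one.

### A.2 Uniformly bounded errors

Suppose $\int e^{a|u|}|K|(du)<\infty$ for some $a>0$, as for the laws in the table. The least favourable variable $\Delta$ in Appendix D then satisfies $\mathbf P(|\Delta|>C\log n)\le n^{-2}$. Conditioning on the complement changes the ideal sample law by at most $1/n$ in total variation, and increases the moment bounds by a factor of at most $1+o(1)$. So Theorem 1 remains true under the additional restriction $|\Delta|\le C\log n$.

A fixed bound on $|\Delta|$ is different, because it permits exponentially growing weights. Let $\mu$ be known, sub-Gaussian and non-Gaussian. By Hadamard's factorization theorem, its moment generating function $H$ has a complex zero $z$, say of multiplicity $d$. The weight $W(x)=x^{d-1}e^{zx}$ has profile zero, and $\mathbf E[DW(R)]=H^{(d)}(z)\,\mathbf Ee^{z\Delta}$. For bounded $\Delta$, small $r_1$ and bounded conditional variance of $\varepsilon$, the ratio in Section 2.1 therefore has the root-$n$ rate. This is the case we attribute to [22].

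## B Notations and Lemmas

Put $\psi(\omega)=\mathbf Ee^{\mathrm i\omega\Delta}$ and $G(\omega)=\mathbf E[\Lambda e^{\mathrm i\omega\Delta}]$. Then $|\psi(\omega)-1|\le|\omega|r_1$. Conditions (A1) and (A2) give
$$\begin{gathered}\mathbf Ee^{\mathrm i\omega R}=\varphi\psi,\qquad \mathbf E[(\Lambda+\varepsilon)e^{\mathrm i\omega R}]=\varphi G,\\ \mathbf E[De^{\mathrm i\omega R}]=-\mathrm i\varphi'\psi+\varphi\,\mathbf E[m(X)e^{\mathrm i\omega\Delta}].\end{gathered} \tag{8}$$
For $\mu\in\mathcal Q$, differentiating (2) gives
$$\ell(\omega)=\int\frac{e^{\mathrm i\omega u}-1}{u}K(du),\qquad L(h)=\int\frac{h(u)}uK(du)\quad\text{if }h(0)=0. \tag{9}$$
The integrands are extended to $u=0$ by continuity.

We use four published results.

**(F1)** (Bochner–Schoenberg–Eberlein; [20, Theorem 1.9.1].) Let $f$ be continuous, and suppose $|\sum_ja_jf(\omega_j)|\le A\sup_u|\sum_ja_je^{\mathrm i\omega_ju}|$ for all finite sums. Then $f$ is the Fourier transform of a complex measure of total variation at most $A$.

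**(F2)** (Marcinkiewicz; [14, Chapter 7].) A characteristic function that equals the exponential of a polynomial near the origin is Gaussian or degenerate.

**(F3)** ([5].) Let $Z_t$ be centered and infinitely divisible with canonical measure $tK$, where $K\ge0$. If $s>2$ and $\int|u|^{s-2}K(du)<\infty$, then $t^{-1}\mathbf E|Z_t|^s\to\int|u|^{s-2}K(du)$ as $t\downarrow0$. For $s=2$ one has $\mathbf EZ_t^2=tK(\mathbb R)$ exactly.

**(F4)** (Carlson–Beurling; [12].) If $F$ is absolutely continuous and $F,F'\in L^2(\mathbb R)$, then $F$ is the Fourier transform of a function $\gamma$ with $\|\gamma\|_{L^1}\le C\|F\|_{L^2}^{1/2}\|F'\|_{L^2}^{1/2}$.

The first lemma shows that using the law of the residuals in place of $\mu$ does not affect the leading bias.

**Lemma 1.** *Fix $h=\sum_ja_je^{\mathrm i\omega_ju}\in\mathcal H_s$. For $r_1\le c$,*
$$\Big|\sum_ja_j\frac{G(\omega_j)}{\psi(\omega_j)}\Big|\le(1+Cr_1)\,r_1^{s-1}r_2 .$$

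The second lemma is the source of the lower bounds.

**Lemma 2.** *Let $(\Delta,V)$ be a random pair independent of $\delta\sim\mu$. Put $R=\delta+\Delta$ and $\varrho(R)=\mathbf E(R-V\mid R)$. Suppose $0<\vartheta\le1$, $\|\Delta\|_s<r_1$ and $\vartheta(\|V\|_s+M)<r_2$. Then*
$$\mathcal R_n\ge\vartheta\big\{1-\vartheta\sqrt n\,\mathbf E|\varrho(R)|\big\}.$$

Both lemmas are proved in Appendix F. We also need the parametric bound
$$\mathcal R_n\ge c\,n^{-1/2}. \tag{10}$$
To see it, take $m=\widehat m$, $g=\widehat g$, independent standard normal $\varepsilon$, and $\theta=\pm c_1n^{-1/2}$. The Kullback–Leibler divergence between the two samples is at most $2c_1^2(\sigma^2+M^2)$. For small $c_1$, the two-point bound gives (10).

## C Proof of Theorem 3

### C.1 Proof of (7)

Let $\widehat A(\omega)$ and $\widehat B(\omega)$ be the sample means of $(\Lambda+\varepsilon)e^{\mathrm i\omega R}$ and $De^{\mathrm i\omega R}$. Let $Z$ be the largest absolute deviation of $\widehat\varphi,\widehat A,\widehat B$ from their expectations, over the finitely many frequencies of $h_1,\dots,h_k$. The summands have bounded second moments, so $\mathbf EZ^2\le C/n$.

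Suppose $r_1\le c$ and $Z\le c$, with $c$ small. Then $|\widehat\varphi-\varphi|\le1/(2k)$ at these frequencies. Hence every profile counted in $\rho_{s,k}$ is eligible, and $|\varphi|\ge1/(2k)$ at the frequencies of every eligible profile. At the latter frequencies, (8) yields
$$\frac{\widehat A}{\widehat\varphi}=\frac G\psi+O(Z),\qquad \frac{\widehat B}{\widehat\varphi}=\ell+\mathbf Em(X)+O(r_1+Z).$$
The second expansion uses $\mathbf E|m(X)\Delta|\le(M+1)r_1$.

Since $\sum_ja_j=h(0)=0$, every eligible $h$ satisfies $\widehat S(h)=L(h)+O(r_1+Z)$. Therefore
$$|\widehat S(\widehat h)|\ge\rho_{s,k}-C(r_1+Z).$$
Before clipping, $\widehat\theta_k-\theta$ equals $\sum_ja_j\widehat A(\omega_j)/\widehat\varphi(\omega_j)$ divided by $\widehat S(\widehat h)$, where $a_j,\omega_j$ belong to $\widehat h$. Clipping cannot increase the error. Lemma 1 now gives
$$|\widehat\theta_k-\theta|\le\frac{(1+Cr_1)r_1^{s-1}r_2+CZ}{\rho_{s,k}-C(r_1+Z)}\le(1+C'r_1)\frac{r_1^{s-1}r_2}{\rho_{s,k}}+C'Z .$$
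On the event $Z>c$, which has probability at most $C/n$, the loss is at most two. Taking expectations proves (7).

### C.2 Proof of (i)

If $\mu\in\mathcal Q$, then (4) and (9) give $\rho_2\le\kappa_2$. It remains to show that $\rho_2<\infty$ implies $\mu\in\mathcal Q$ and $\|K\|\le\rho_2$.

Extend $L$ linearly to complex admissible trigonometric polynomials. Since $\ell(-\omega)=\overline{\ell(\omega)}$, we have $L(\bar h)=\overline{L(h)}$. For a suitable real $\alpha$ it follows that $|L(h)|=L(\operatorname{Re}(e^{\mathrm i\alpha}h))$. Thus
$$|L(h)|\le\rho_2\quad\text{for every complex admissible }h\text{ with }|h(u)|\le|u|. \tag{11}$$

Suppose $\varphi$ has a real zero, and let $\omega_0$ be the smallest positive one. For $0<\omega<\omega_0$, apply (11) to $h(u)=(e^{\mathrm i\omega u}-1)/\omega$. This gives $|\ell(\omega)|\le\rho_2\omega$, and hence $|\varphi(\omega)|\ge e^{-\rho_2\omega^2/2}$. Letting $\omega\uparrow\omega_0$ gives a contradiction. So $\varphi$ has no real zero, and $f=-\mathrm i\ell'=-(\log\varphi)''$ is continuous on $\mathbb R$.

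Let $T(u)=\sum_ja_je^{\mathrm i\omega_ju}$ satisfy $\sup|T|\le1$. Apply (11) to $T(u)(e^{\mathrm itu}-1)/(\mathrm it)$ to obtain
$$\Big|\sum_ja_j\frac{\ell(\omega_j+t)-\ell(\omega_j)}{\mathrm it}\Big|\le\rho_2 .$$
Letting $t\to0$ gives $|\sum_ja_jf(\omega_j)|\le\rho_2$. By (F1), $f(\omega)=\int e^{\mathrm i\omega u}K(du)$ with $\|K\|\le\rho_2$. The measure $K$ is real because $f(-\omega)=\overline{f(\omega)}$. Integrating twice, with $\log\varphi(0)=(\log\varphi)'(0)=0$, gives (2).

### C.3 Proof of (ii)

Again (9) gives $\rho_s\le\kappa_s$. By regularity of $K$, the number $\kappa_s$ is the supremum of $\int h_0(u)u^{-1}K(du)$ over continuous functions $h_0$ that have compact support in $\mathbb R\setminus\{0\}$ and satisfy (4). Fix such an $h_0$.

Choose $A$ so that the support of $h_0$ lies in $(-A,A)$, and let $h_A$ be its $2A$-periodic extension. Then $h_A$ also satisfies (4). Put $w(u)=\{1-\cos(\pi u/A)\}^d$ with an integer $d$ such that $2d>\lceil s\rceil^2$. There is $C_A$ with $w(u)\le C_A\min(|u|,|u|^{s-1})$.

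The function $h_A/w$, set to zero near the zeros of $w$, is continuous and periodic. Approximate it uniformly within $\eta$ by a real trigonometric polynomial $T$, and put $h=wT$. Then $|h-h_A|\le\eta w$, so $h/(1+C_A\eta)\in\mathcal H_s$. This profile is admissible because $\mu\in\mathcal Q$. By (9),
$$\Big|L(h)-\int\frac{h_0(u)}uK(du)\Big|\le\Big(C_A\eta+\frac{\sup|h_0|}A\Big)\|K\| .$$
Let $\eta\to0$ and then $A\to\infty$. This proves $\rho_s\ge\kappa_s$.

### C.4 Proof of (iii)

Let $I_0$ be a symmetric interval around zero on which $\varphi\ne0$, and put $J=\lceil s\rceil$. Consider a trigonometric polynomial $h$ with frequencies in $I_0$ such that $\sum_ja_j\omega_j^l=0$ for $0\le l\le J^2$. Its real and imaginary parts are multiples of admissible members of $\mathcal H_s$. If $\rho_s=0$, then $L(h)=0$ for all such $h$.

In that case all divided differences of $\ell$ of order $J^2+1$ vanish on $I_0$. So $\ell$ is a polynomial there, and $\mu$ is Gaussian by (F2). ∎

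## D Proof of Theorem 1 and its Corollaries

### D.1 Upper bound

Divide (7) by $r_1^{s-1}r_2$ and pass to the limit with $k$ fixed. Then let $k\to\infty$. Parts (i) and (ii) of Theorem 3 give
$$\limsup\frac{\mathcal R_n}{r_1^{s-1}r_2}\le\frac1{\kappa_s}.$$
This proves Theorem 1 when $\kappa_s=\infty$.

### D.2 Lower bound

Suppose $0<\kappa_s<\infty$, and let $K=K_+-K_-$ be the Jordan decomposition. For $t>0$, let $\Delta_+$ and $\Delta_-$ be independent, centered and infinitely divisible, with canonical measures $tK_+$ and $tK_-$. Take them independent of $\delta$, and define
$$\Delta=\Delta_++\Delta_-,\qquad V=\Delta+\frac{\Delta_+-\Delta_-}t .$$
Let $\ell_\pm$ be given by (9) with $K_\pm$ in place of $K$, so that $\ell=\ell_+-\ell_-$. Independence gives
$$\mathbf E[\delta e^{\mathrm i\omega R}]=\ell(\omega)\,\mathbf Ee^{\mathrm i\omega R},\qquad \mathbf E[\Delta_\pm e^{\mathrm i\omega R}]=t\,\ell_\pm(\omega)\,\mathbf Ee^{\mathrm i\omega R}.$$
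Since $R-V=\delta-(\Delta_+-\Delta_-)/t$, we obtain $\mathbf E[(R-V)e^{\mathrm i\omega R}]=0$ for all $\omega$. By uniqueness of Fourier transforms, $\varrho(R)=0$.

Fix $\eta\in(0,1)$ and choose
$$t=(1-\eta)\frac{r_1^s}{\kappa_s},\qquad \vartheta=(1-\eta)\frac{r_1^{s-1}r_2}{\kappa_s}.$$
The variable $\Delta$ has canonical measure $t|K|$. The variable $\Delta_+-\Delta_-$ has the same canonical measure with $K_-$ reflected. By (F3), both have $L^s$ norm $\{(1-\eta)^{1/s}+o(1)\}r_1$ as $r_1\to0$. Since $\vartheta/t=r_2/r_1$,
$$\vartheta(\|V\|_s+M)\le\vartheta(1+M)+\frac{r_2}{r_1}\|\Delta_+-\Delta_-\|_s=\{(1-\eta)^{1/s}+o(1)\}\,r_2 .$$
The $o(1)$ terms do not depend on $n$ or $r_2$. For all small $r_1$, Lemma 2 therefore gives
$$\mathcal R_n\ge(1-\eta)\,r_1^{s-1}r_2/\kappa_s\qquad\text{for every }n\text{ and }r_2. \tag{12}$$
Letting $\eta\downarrow0$ completes the proof of Theorem 1. ∎

### D.3 The corollaries

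For $\mu\in\mathcal Q$ we have $\sigma^2=K(\mathbb R)\le\|K\|$, with equality exactly when $K\ge0$. This and Theorem 1 prove Corollary 1.

Corollary 2(b) follows from (7) and parts (i) and (iii) of Theorem 3. Part (c) then follows from (10) and (12).

For part (a), use (7) with $s=2$, which applies because $\|\cdot\|_2\le\|\cdot\|_s$. For the lower bound, use the construction in D.2 with $\Delta\sim N(0,t\sigma^2)$ and $V=(1+1/t)\Delta$. Choose $t$ so that $\|\Delta\|_s=r_1/2$. Then $\|V\|_s\le C/r_1$, and Lemma 2 applies with $\vartheta=cr_1r_2$. Combine this with (10). ∎

## E Proof of Theorem 2

### E.1 Proof of (a)

The lower bound is (10). For the upper bound, take $r_1$ small enough that $|\psi|\ge1/2$ on $I$.

Let $\widehat\varphi_a$ be the empirical characteristic function from $\mathcal I_a$. Put $E=\widehat\varphi_a-\varphi\psi$ and $Z=\sup_I|E|$. The inequality $Z^2\le C\int_I(|E|^2+|E'|^2)$ gives
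$$\mathbf EZ^2\le C(1+\mathbf ER^2)/n\le C'/n .$$
By the definition of $\widehat\omega$ and the identity $\varphi(\omega_0)=0$,
$$|\varphi(\widehat\omega)\psi(\widehat\omega)|\le|\widehat\varphi_a(\omega_0)|+Z\le2Z .$$
Hence $|\varphi(\widehat\omega)|\le4Z$.

Condition on the first half of the sample, and consider the averages over $\mathcal I_b$ of $(\Lambda+\varepsilon)e^{\mathrm i\widehat\omega R}$ and $De^{\mathrm i\widehat\omega R}$. Both have variance at most $C/n$. By (8), the first has a mean of modulus at most $4Z$. The second has a mean of modulus at least $\frac12\min_I|\varphi'|-4(M+1)Z$.

So the second average exceeds a positive constant in modulus, except on an event of probability $C/n$. The error of (6) is at most the modulus of the ratio of the two averages, and also at most two. This gives $\mathbf E|\widehat\theta_I-\theta|\le Cn^{-1/2}$.

### E.2 Proof of (b)

We use the Beurling–Pollard argument from spectral synthesis [12]. Let $\Delta$ be a nondegenerate centered Gaussian variable with $\|\Delta\|_s<r_1$, density $\pi$ and characteristic function $\psi$. Let $\nu(dx)=x\,\mu(dx)$. The Fourier transform of $\nu*\pi$ is $F=-\mathrm i\varphi'\psi$.

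We claim that for every $\tau>0$ there is a real, bounded, compactly supported $\gamma$ with
$$\|\nu*\pi-\mu*\gamma\|_{L^1}\le\tau. \tag{13}$$

Let $\mathcal Z$ be the real zero set of $\varphi$. By assumption $\varphi'=0$ on $\mathcal Z$, and $|\varphi''|\le\sigma^2$. Hence $|\varphi'(\omega)|\le\sigma^2\operatorname{dist}(\omega,\mathcal Z)$. Define the cutoffs
$$\chi(\omega)=\min\{1,(2-\operatorname{dist}(\omega,\mathcal Z)/\eta)_+\},\qquad \beta(\omega)=\min\{1,(A+1-|\omega|)_+\},$$
where $0<\eta\le1$, and take $\chi=0$ if $\mathcal Z$ is empty.

The function $F(1-\chi)\beta/\varphi$ is Lipschitz and has compact support disjoint from $\mathcal Z$. By (F4) it is the Fourier transform of some $\gamma_0\in L^1$, which is real by Hermitian symmetry. The Fourier transform of $\nu*\pi-\mu*\gamma_0$ is
$$F(1-\beta)+F\chi\beta .$$
The first term and its derivative tend to zero in $L^2$ as $A\to\infty$, by the Gaussian decay of $\psi$.

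For the second term, $|F|\le2\sigma^2\eta\,\psi$ on the support of $\chi$, and $|\chi'|\le1/\eta$. So its $L^2$ norm is $O(\eta)$ and the $L^2$ norm of its derivative is $O(1)$. Here the constants may depend on the fixed $\psi$, but not on $A$ or $\eta$.

By (F4), $\|\nu*\pi-\mu*\gamma_0\|_{L^1}\le\tau/2$ for large $A$ and small $\eta$. Approximating $\gamma_0$ in $L^1$ within $\tau/2$ by a bounded, compactly supported function proves (13).

Now set $V=\Delta+\gamma(\Delta)/\pi(\Delta)$, which belongs to $L^s$. The signed measure $B\mapsto\mathbf E[(R-V)\mathbf 1(R\in B)]$ has density $\nu*\pi-\mu*\gamma$. Thus $\mathbf E|\varrho(R)|\le\tau$.

The pair $(\Delta,V)$ does not depend on $n$. For large $n$, Lemma 2 applies with $\vartheta=1/(2\tau\sqrt n)$ and gives $\sqrt n\,\mathcal R_n\ge1/(4\tau)$. Since $\tau$ is arbitrary, part (b) follows. ∎

## F Proofs of Extra Lemmas

### F.1 Proof of Lemma 1

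All expansions below are at the finitely many frequencies of $h$. There $1/\psi=1+O(r_1)$.

First let $s=2$, and put $\Lambda_0=\Lambda-\mathbf E\Lambda$. We have $\mathbf E[\Lambda_0e^{\mathrm i\omega\Delta}]=\mathbf E[\Lambda_0(e^{\mathrm i\omega\Delta}-1)]=O(r_1r_2)$. Therefore
$$\frac G\psi=\mathbf E\Lambda+\mathbf E[\Lambda_0e^{\mathrm i\omega\Delta}]+O(r_1^2r_2).$$
Multiply by $a_j$ and sum. The first term drops out because $\sum_ja_j=0$. The second gives $\mathbf E[\Lambda_0h(\Delta)]$, which is at most $r_1r_2$ in modulus by (4) and the Cauchy–Schwarz inequality.

Now let $s>2$ and $J=\lceil s\rceil$. For real $b>0$ and $x$,
$$\Big|e^{\mathrm ix}-\sum_{0\le l<b}\frac{(\mathrm ix)^l}{l!}\Big|\le2|x|^b .$$
Apply this with $b=s-1$ and $b=s$, together with Hölder's inequality. We obtain polynomials $P_G$ and $P_\psi$ in $\omega$, of degrees at most $J-2$ and $J-1$, such that
$$G=P_G+O(r_1^{s-1}r_2),\quad P_G=O(r_2),\qquad \psi=P_\psi+O(r_1^s),\quad P_\psi=1+O(r_1).$$
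The geometric series gives $1/\psi-1=P+O(r_1^s)$, where $P=\sum_{l=1}^{J-1}(1-P_\psi)^l=O(r_1)$. Consequently,
$$\frac G\psi=G+PP_G+O(r_1^sr_2).$$
The polynomial $PP_G$ has degree at most $J^2$. The definition of $\mathcal H_s$ gives $\sum_ja_j\omega_j^l=0$ for $l\le J^2$, so this polynomial contributes nothing to the sum. Finally,
$$\Big|\sum_ja_jG(\omega_j)\Big|=|\mathbf E[\Lambda h(\Delta)]|\le\|\Lambda\|_s\|\Delta\|_s^{s-1}\le r_1^{s-1}r_2 . \qquad∎$$

### F.2 Proof of Lemma 2

**Step 1: two ideal experiments.** Put $U=\mathbf E(V\mid R)-V$, so that $R-V=\varrho(R)+U$. Fix a version $Q_x$ of the conditional law of $U$ given $R=x$ that has mean zero and finite variance for every $x$.

Given $R=x$, draw $U'\sim Q_x$ and $\zeta\sim N\big(0,|\varrho(x)|/\mathbf E|\varrho(R)|\big)$, independently of each other and of all other variables. Take $\zeta=0$ if $\mathbf E|\varrho(R)|=0$. For each sign define
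$$\varepsilon_\pm=\mp\vartheta U'+\zeta,\qquad \widetilde Y_\pm=\pm\vartheta(R-V)+\varepsilon_\pm=\pm\vartheta\varrho(R)\pm\vartheta(U-U')+\zeta .$$
Then $\mathbf E\varepsilon_\pm^2\le\vartheta^2\|V\|_2^2+1<2$.

Given $R$, the variable $U-U'$ is symmetric and independent of $\zeta$. So the laws of $(R,\widetilde Y_+)$ and $(R,\widetilde Y_-)$ arise by applying one Markov kernel to $(R,\pm\vartheta\varrho(R)+\zeta)$. Their Kullback–Leibler divergence is therefore at most $2\vartheta^2(\mathbf E|\varrho(R)|)^2$. By Pinsker's inequality, the total variation distance between their $n$-fold products is at most $\vartheta\sqrt n\,\mathbf E|\varrho(R)|$.

**Step 2: embedding in the model.** Partition the covariate space into $N$ cells of equal probability, and let $l(x)$ be the cell containing $x$. Draw i.i.d. copies $(\Delta_l,V_l)$ of $(\Delta,V)$, one per cell. For each sign set
$$\theta=\pm\vartheta,\qquad m(x)=\widehat m(x)+\Delta_{l(x)},\qquad g(x)=\widehat g(x)-\theta\{\widehat m(x)+V_{l(x)}\}.$$
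Given $(D,X)$, draw $\varepsilon$ from the conditional law of $\varepsilon_\pm$ at $R=D-\widehat m(X)$. This law has mean zero, and $\widetilde Y=\pm\vartheta(R-V_{l(X)})+\varepsilon$.

As $N\to\infty$, the law of large numbers gives three almost sure bounds. The $L^s$ error of $\widehat m$ tends to $\|\Delta\|_s<r_1$. The $L^s$ error of $\widehat g$ has upper limit at most $\vartheta(M+\|V\|_s)<r_2$. The variance of $\varepsilon$ tends to $\mathbf E\varepsilon_\pm^2<2$. Hence the random model belongs to $\mathcal P$ with prior probability tending to one.

With probability at least $1-n^2/N$, the covariates $X_1,\dots,X_n$ lie in distinct cells. Given any such covariates, and averaging over the prior, the pairs $(R_i,\widetilde Y_i)$ are i.i.d. from the ideal experiment. The data are in one-to-one correspondence with $(X_i,R_i,\widetilde Y_i)_{i\le n}$. So the two mixture laws $\mathbf P_\pm$ of the data satisfy
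$$\mathrm{TV}(\mathbf P_+,\mathbf P_-)\le\vartheta\sqrt n\,\mathbf E|\varrho(R)|+n^2/N .$$

**Step 3: testing.** We may assume that $\widehat\theta$ takes values in $[-1,1]$, so the loss is at most two. Since $|\widehat\theta-\vartheta|+|\widehat\theta+\vartheta|\ge2\vartheta$,
$$\tfrac12\big(\mathbf E_+|\widehat\theta-\vartheta|+\mathbf E_-|\widehat\theta+\vartheta|\big)\ge\vartheta\{1-\mathrm{TV}(\mathbf P_+,\mathbf P_-)\}.$$
Models outside $\mathcal P$ contribute $o(1)$ to the left side as $N\to\infty$, uniformly in $\widehat\theta$. Letting $N\to\infty$ with $n$ fixed proves the lemma. ∎
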